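\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\sx}{\mathsf x}
\newcommand{\ff}{\mathsf f}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Perturbative invariants at roots of unity]{Topological invariance of the Dimofte--Garoufalidis series at roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

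\begin{abstract}
Dimofte and Garoufalidis attached a formal power series to a root of unity and a Neumann--Zagier datum with a unimodular matrix. They conjectured that every hyperbolic knot has such a datum, and that the series depends only on the knot up to an explicit ambiguity. We prove both assertions, at every root of unity and to all orders, with the conjectured ambiguity. We extend the series to all cusped hyperbolic 3-manifolds and all essential triangulations. We also sharpen the arithmetic theorems of Dimofte and Garoufalidis and remove their nonvanishing hypothesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Power series at roots of unity}

According to Zagier's Quantum Modularity Conjecture \cite{Za}, the asymptotics of the Kashaev invariant of a hyperbolic knot near a root of unity $\zeta$ are governed by a formal power series. Dimofte and Garoufalidis \cite{DG2} proposed a formula $\phi_{\gamma,\zeta}(\hbar)$ for it. The input $\gamma$ is a Neumann--Zagier datum that is \emph{$\Z$-nondegenerate}, meaning that one of its two matrices is invertible over $\Z$.

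Let $k$ be the order of $\zeta$ and $F$ the trace field. The main theorems of \cite{DG2} state that $\phi_{\gamma,\zeta}(0)^{2k}\in F(\zeta)$ and that, if $\phi_{\gamma,\zeta}(0)\ne0$, the series $\phi_{\gamma,\zeta}(\hbar)/\phi_{\gamma,\zeta}(0)$ has coefficients in $F(\zeta)$. Conjecture~2.9 of that paper makes three assertions: a suitable $\gamma$ always exists; the series is independent of $\gamma$ up to powers of $\zeta^{1/12}$ and $e^{\hbar/24k}$; and it is the series of the Quantum Modularity Conjecture.

The aim of this paper is to prove the first two assertions. The main points are as follows.

\smallskip\noindent(a) Every hyperbolic knot or link has a $\Z$-nondegenerate datum. Theorem~\ref{thm.exist} determines all cusped manifolds and peripheral curves that have one.

\smallskip\noindent(b) For every $k$, the whole series is a topological invariant, with the conjectured ambiguity (Theorem~\ref{thm.inv}).

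\smallskip\noindent(c) The invariant is defined for every cusped hyperbolic 3-manifold and every choice of peripheral curves. Any essential triangulation computes it, whatever its Neumann--Zagier matrices.

\smallskip\noindent(d) For a knot, the series is the product of the 1-loop invariant at $\zeta=1$, a $k$-th root of some $\varepsilon\in F(\zeta)^\times$, and a series over $F(\zeta)$. The order of $\varepsilon$ at every prime not dividing $k$ is a multiple of $k$ (Theorem~\ref{thm.arith}).

\smallskip
The third assertion contains Kashaev's Volume Conjecture, and we do not prove it. Nor do we prove that the constant term never vanishes; none of our statements requires this.

\subsection{Earlier work}

At $\zeta=1$, invariance of the constant term is due to Dimofte--Garoufalidis \cite{DG1} and, for all essential triangulations, to Pandey--Wong \cite{PW} and Kalelkar--Schleimer--Segerman \cite{KSS}. Ming--Wu \cite{MW} recently identified it with the adjoint torsion. Invariance of the full series at $\zeta=1$ is the theorem of Garoufalidis--Storzer--Wheeler \cite{GSW}, which is the result closest to ours.

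At other roots of unity, Garoufalidis--Scholze--Wheeler--Zagier \cite{GSWZ} placed such series in modules over the Habiro ring of a number field. Garoufalidis and Yu \cite[Sec.~1]{GY} remark that invariance follows by combining \cite{GSW} with \cite{GSWZ}, or from older work of Kashaev and Reshetikhin. For the constant terms they refer to work of Garoufalidis and Wheeler, which we have not seen. The gluing in \cite{GSWZ} links $\zeta=1$ only to roots of unity of order prime to an integer divisible by $6$ and by the discriminant of $F$. Our proof is independent of it and has no exceptional orders. The existence of $\Z$-nondegenerate data was checked in \cite{DG2} for 502 knots, and we know of no earlier general proof. For $k$ prime to an integer depending on $F$, Calegari--Garoufalidis--Zagier \cite{CGZ} give finer information than (d) on the $k$-th root.

Our method is to regard the series as a linear functional, given by the gluing equations, applied to a product of tetrahedron states. This point of view and the operator equations come from Dimofte \cite{Di1,Di2}. The pentagon identity goes back to Faddeev--Kashaev \cite{FK}, and its forms at roots of unity appear in \cite{BR,BB}. Proving identities between formal Gaussian integrals by difference equations is an idea of \cite{GSW}, and the connection in Section~\ref{sub.hor} is of the kind used by Fedosov \cite{Fe}. We work without choosing a polarization, so no matrix has to be inverted along a sequence of moves. The constants in the local identities are then fixed by a symmetry of order three and by a limit in which all states become linear.

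\section{The series $\phi_{\gamma,\zeta}$}

\subsection{Triangulations and gluing equations}\label{sub.NZ}

Let $M$ be a connected, oriented, cusped hyperbolic 3-manifold of finite volume. Let $\mu$ consist of one essential simple closed curve on each cusp torus, and let $M(\mu)$ be the Dehn filling along $\mu$. For a knot or link, $\mu$ is the set of meridians.

An ideal triangulation $\cT$ with $N$ tetrahedra is \emph{essential} if no edge can be homotoped into a cusp. The complete structure then gives the tetrahedra shapes
\[z_j,\qquad z_j'=(1-z_j)^{-1},\qquad z_j''=1-z_j^{-1}\]
in $\C\setminus\{0,1\}$. As in \cite{DG2}, no sign condition is put on $\operatorname{Im}z_j$. The shapes lie in the invariant trace field $F$, which for a knot is the trace field \cite{NR}.

Represent the three pairs of opposite edges of the $j$-th tetrahedron by symbols $e_j,e_j',e_j''$, called angles. The choice of which one is $e_j$ is a \emph{quad}. Let $\tilde H$ be the abelian group generated by the angles and a symbol $r$, with relations $e_j+e_j'+e_j''=r$. Put $H=\tilde H/\Z r=\bigoplus H_j$. It has the unimodular alternating form with
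\[\omega(e_j,e_j')=\omega(e_j',e_j'')=\omega(e_j'',e_j)=1 .\]
We use the same letter for an element of $\tilde H$ and its image in $H$.

An edge gives the vector (sum of the angles around it) $-\,2r$. A normal curve representing a component of $\mu$ gives the sum of the corners it cuts off on its left, minus those on its right. Let $\tilde L_0\subset\tilde H$ be the span of these vectors. It does not depend on the normal representatives, since pushing a curve across a vertex adds or subtracts an edge vector. Let $L_0$ be its image in $H$, and let $L=H\cap\Q L_0$.

A \emph{flattening} is a homomorphism $\ff:\tilde H\to\Z$ with $\ff(r)=1$ and $\ff(\tilde L_0)=0$. Write $f_j,f_j',f_j''$ for its values on the angles. It defines a character $y:H\to\C^\times$ by
\begin{equation}\label{eq.y}
y(e_j)=(-1)^{f_j}z_j,\qquad y(e_j')=(-1)^{f_j'}z_j',\qquad y(e_j'')=(-1)^{f_j''}z_j''.
\end{equation}
The gluing equations say that $y$ is trivial on $L_0$.

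A \emph{Neumann--Zagier datum} $\gamma=(\bA,\bB,\nu,z,f,f'')$ records an essential triangulation with quads, its shapes, a flattening, and a basis
\[\textstyle\sum_j(\bA_{ij}e_j+\bB_{ij}e_j'')-\nu_ir\qquad(i=1,\dots,N)\]
of $\tilde L_0$. It is \emph{$\Z$-nondegenerate} if $\det\bB=\pm1$. With $\Delta_z=\operatorname{diag}(z_j)$ and $z^f=\prod z_j^{f_j}$, put
\[D=\det(\bA\Delta_{z''}+\bB\Delta_z^{-1}),\qquad \delta=D\,z^{f''}z''^{-f}\in F .\]

We use three known facts.
\begin{itemize}
\item[(T1)] $L_0$ is isotropic of rank $N$, the module $L_0\otimes\Z[\frac12]$ is a direct summand of $H\otimes\Z[\frac12]$, and flattenings exist \cite{NZ}, \cite[Thm.~4.1, Lem.~6.1]{Ne}.
\item[(T2)] Any two essential triangulations are joined by 2--3 moves, 0--2 moves and their inverses, through essential triangulations \cite[Cor.~1.2]{KSS}.
\item[(T3)] Subdividing the Epstein--Penner decomposition, and inserting flat tetrahedra if necessary, gives an essential triangulation on which the gluing equations hold in logarithmic form, with all arguments in $[0,\pi]$. For this triangulation $D\ne0$. See \cite[Secs.~2.2--2.3]{GSW} and, for the last statement, also \cite[Thm.~1.1]{MW}.
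\end{itemize}

\subsection{The series at level $k$}

Fix $k\ge1$ and a primitive $2k$-th root of unity $\xi$, and put $\zeta=\xi^2$ and $h=\hbar^{1/2}$. Define $D_k^*(x)=\prod_{a=1}^{k-1}(1-\zeta^{-a}x)^a$ and
\[
\psi_\hbar(x,\theta,m)=\exp\Bigg(\sum_{\substack{n,j\ge0\\2n+j>2}}\frac{h^{2n+j-2}(-x)^j}{n!\,j!\,k^j}\sum_{a=1}^kB_n\Big(\frac ak\Big)\Li_{2-n-j}(\zeta^{m+a}\theta^{-1})\Bigg),
\]
where the $B_n$ are the Bernoulli polynomials. All the polylogarithms here are rational functions.

Let $\gamma$ be $\Z$-nondegenerate. Put $Q=\bB^{-1}\bA$, which is symmetric, and $\eta=\bB^{-1}\nu=Qf+f''$. Choose $\theta_j$ with $\theta_j^k=z_j$. For $m\in(\Z/k)^N$ set
\begin{align*}
a_m(\theta)&=(-\xi)^{m\cdot Qm}\,\xi^{m\cdot\eta}\prod_j\frac{\theta_j^{-(Qm)_j}}{(\zeta\theta_j^{-1};\zeta)_{m_j}},\\
J_m(\theta)&=\Big\la\exp\Big(-\frac h{2k}x\cdot\eta+\frac\hbar{8k}f\cdot\eta\Big)\prod_j\psi_\hbar(x_j,\theta_j,m_j)\Big\ra .
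\end{align*}
The bracket is normalized formal Gaussian integration with weight $\exp(-x\cdot(\Delta_{z'}-Q)x/2k)$. The series of Dimofte and Garoufalidis is
\begin{equation}\label{eq.DG}
\phi_{\gamma,\zeta}(\hbar)=\frac{\prod_jD_k^*(\theta_j^{-1})^{1/k}}{k^{N/2}\sqrt{D\,z^{f''/k}z''^{-f/k}}}\sum_{m\in(\Z/k)^N}a_m(\theta)J_m(\theta).
\end{equation}
For $\xi=e^{\pi i/k}$ this is the product $\tau_{\gamma,k}\phi^+_{\gamma,\zeta}$ of \cite{DG2}, with the sum $\sum a_m$ cancelled. Our $\psi_\hbar$ is the one given by the Feynman rules of \cite[Sec.~2.4]{DG2}. By Lemma~\ref{lem.parity} below, $a_m$ depends on $\xi$ only through $\zeta$.

\subsection{Existence, invariance and arithmeticity}

Let $U_n$ be the group of $n$-th roots of unity, and put
\[\Gamma_0=U_{4k}\cdot e^{\hbar\Z/8k},\qquad\Gamma=U_{12k}\cdot e^{\hbar\Z/24k}.\]
We write $\doteq$ for equality up to a factor in $\Gamma_0$, and $\approx$ for equality up to a factor in $\Gamma$.

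\begin{theorem}\label{thm.exist}
The pair $(M,\mu)$ has a $\Z$-nondegenerate datum if and only if $H_1(M(\mu);\Z/2)=0$. In particular, every hyperbolic knot or link in $S^3$ has one.
\end{theorem}

The triangulations we construct are essential, but in general not positively oriented.

\begin{theorem}\label{thm.inv}
For every $(M,\mu)$ and every $\xi$, formula \eqref{eq.Phi} below attaches to each essential triangulation a series $\Phi_{M,\mu,\xi}\in\C[\![\hbar]\!]$. Up to a factor in $\Gamma$, it is independent of the triangulation and of all other choices. For every $\Z$-nondegenerate datum $\gamma$ of $(M,\mu)$,
\[\phi_{\gamma,\zeta}\approx\Phi_{M,\mu,\xi}.\]
\end{theorem}

In the notation of \cite{DG2}, it follows that $\tau_{\gamma,k}^{12k}$ is a topological invariant. When it is nonzero, so are $S_{\gamma,2,k}$ modulo $\frac1{24k}\Z$ and all $S_{\gamma,n,k}$ with $n\ge3$.

\begin{theorem}\label{thm.arith}
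\textup{(a)} For every $(M,\mu)$, the series $\Phi_{M,\mu,\xi}$ is a constant multiple of a series in $F(\xi)[\![\hbar]\!]$.

\textup{(b)} If $H_1(M(\mu);\Z/2)=0$, then
\[\Phi_{M,\mu,\xi}\approx\delta^{-1/2}\,\varepsilon^{1/k}\,g(\hbar),\qquad\varepsilon\in F(\zeta)^\times,\quad g\in F(\zeta)[\![\hbar]\!],\]
where $k$ divides $\ord_{\mathfrak p}\varepsilon$ for every prime $\mathfrak p\nmid k$ of $F(\zeta)$.
\end{theorem}

\begin{remark}
The computations of \cite[Sec.~6.2]{DG2} indicate that the primes dividing $k$ must be excluded. For the $(-2,3,7)$ pretzel knot and $k=2$, they give $\varepsilon$ odd order at the prime $2$.
\end{remark}

\section{States}

In this section $H$ is any lattice of rank $2N$ with a unimodular alternating form $\omega$. The letter $I$ denotes a primitive isotropic sublattice, and $H_I=I^\perp/I$.

\subsection{The finite Heisenberg representation}

Choose a symplectic basis $e_j,e_j''$ with $\omega(e_j'',e_j)=1$. Let $\cV=\cV(H)$ be the Hermitian space of functions on $(\Z/k)^N$, with orthonormal basis $\delta_m$. For $v=a\cdot e+b\cdot e''$ put
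\[(\sx^vg)(m)=(-\xi)^{a\cdot b}\zeta^{-a\cdot m}g(m-b).\]
These unitary operators satisfy $\sx^v\sx^w=(-\xi)^{\omega(v,w)}\sx^{v+w}$, and $\sx^v=1$ for $v\in kH$. The space $\cV$ is the only irreducible representation of these relations. For $v\notin kH$ the trace of $\sx^v$ is zero.

Let $\Sigma=U_{4k}\cdot\mathbb R_{\ge0}$. Call a vector \emph{standard} if it is obtained from $\delta_0$ by applying scalars in $\Sigma$, operators $\sx^v$, and spectral projections of the $\sx^v$.

\begin{lemma}\label{lem.gauss}
The inner product of two standard vectors lies in $\Sigma$.
\end{lemma}

\begin{proof}
The projection onto $\delta_0$ is a product of spectral projections. So up to a factor in $\Sigma$, the inner product is the trace of a product of operators $\sx^v$ and projections $k^{-1}\sum_j\zeta^{aj}\sx^{jv}$. Expand the product. The terms with nonzero trace, if any, are indexed by a coset of a finite abelian group $G$. Hence the trace is an element of $\Sigma$ times $S=\sum_{x\in G}g(x)$, where $g:G\to U_{2k}$ satisfies $g(x+x')=g(x)g(x')\beta(x,x')$ for a bicharacter $\beta$.

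Suppose $S\ne0$. The sum factors over the Sylow subgroups of $G$. On the $\ell$-Sylow subgroup, $g$ takes values in roots of unity of $\ell$-power order, and the corresponding factor $S_\ell$ satisfies
\[S_\ell\bar S_\ell=|G_\ell|\sum_{x\in\operatorname{rad}\beta|_{G_\ell}}g(x).\]
This is a power of $\ell$, since $g$ is a character on the radical. A cyclotomic field of $\ell$-power level has only one prime above $\ell$. So $S_\ell/\bar S_\ell$ is a unit all of whose conjugates have modulus one, hence a root of unity. Thus $S/\bar S$ is a root of unity in $\Q(\xi)$. It lies in $U_{2k}$, and $S/|S|\in U_{4k}$.
\end{proof}

In particular, proportional standard vectors of equal norm differ by a factor in $U_{4k}$.

The subspace of $\cV$ fixed by all $\sx^v$ with $v\in I$ has dimension $k^{N-\operatorname{rk}I}$, and carries the irreducible representation attached to $H_I$. So for any symplectic basis of $H_I$ there is an isometric intertwiner
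\[i_I:\cV(H_I)\to\cV(H)\]
onto this subspace, unique up to a phase. The vector $i_I\delta_0$ spans a joint eigenline of a Lagrangian sublattice. That line contains a nonzero standard vector, namely the projection of a suitable $\delta_m$. We fix the phase so that $i_I\delta_0$ is standard. Then $i_I$ takes standard vectors to standard vectors, and this property determines it up to $U_{4k}$.

By this uniqueness, the maps $i_I$ are compatible with composition and with tensor products, up to $U_{4k}$. The case $I=0$ identifies the spaces $\cV$ built from different bases, and we use this identification throughout.

\subsection{Fock modules and reduction}

Let $W$ be the Weyl algebra with generators $\hat v$, linear in $v\in H\otimes\C$, and relations $[\hat v,\hat w]=\omega(v,w)/k$. A Lagrangian subspace $T\subset H\otimes\C$ has the simple Fock module $W/W\hat T$. Given a basis $t$ of $T$ we write $|t\ra$ for the generator, with the convention
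\[|gt\ra=(\det g)^{-1/2}|t\ra\qquad(g\in GL_N(\C)).\]
If $l$ is a basis of a Lagrangian transverse to $T$, there is a unique functional $\la l|$ on the Fock module with
\[\la l|\hat l_j=0,\qquad\la l|t\ra=\det\big(\omega(t_i,l_j)\big)^{-1/2}.\]
Signs of square roots are absorbed in $\Gamma_0$.

A \emph{state} at a character $\chi:H\to\C^\times$ is an element of $(W/W\hat T\otimes\cV)[\![h]\!]$. Put $s=\xi e^{\hbar/2k}$ and $q=s^2$. The operators
\[X^v=\chi(v)\,e^{h\hat v}\,\sx^v\qquad(v\in H)\]
act on states and satisfy $X^vX^w=(-s)^{\omega(v,w)}X^{v+w}$.

Two operations change the character. For $n\in H$, the operator $\sx^n$ takes states at $\chi$ to states at $\chi\zeta^{\omega(n,\cdot)}$ and intertwines all $X^v$. Two characters with the same $k$-th power differ in this way, and if both are trivial on $I$ we can take $n\in I^\perp$. For $p\in H$, the operator
\[R_p=\chi(p)^{1/2}e^{h\hat p/2}\]
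takes states at $\chi$ to states at $\chi\xi^{-\omega(p,\cdot)}$. The Weyl relations give
\begin{equation}\label{eq.R}
X^vR_p=s^{-\omega(p,v)}R_pX^v,\qquad R_pR_{p'}\doteq R_{p+p'},\qquad R_p\sx^n\doteq\sx^nR_p .
\end{equation}

We next relate states for $H$ and for $H_I$. A bar denotes the image modulo $I$. Suppose $T\cap(I\otimes\C)=0$. Take $t=(t^0,t^1)$ with $t^0$ dual to a $\Z$-basis of $I$ and $t^1\subset I^\perp\otimes\C$. By the Poincar\'e--Birkhoff--Witt theorem, the Fock module is generated from $|t\ra$ by the subalgebra $W(I^\perp)$, and its quotient by the images of the $\hat c$, $c\in I$, is the Fock module of $\bar t^1$. Define
\[\red_I\big(w|t\ra\otimes g\big)=\bar w|\bar t^1\ra\otimes i_I^*g\qquad(w\in W(I^\perp)).\]
In the other direction, define
\[\ind_I\big(\bar w|\bar t\ra\otimes g\big)=k^{\operatorname{rk}I/2}\,w|t,c\ra\otimes i_Ig,\]
where $c$ is a $\Z$-basis of $I$ and $w,t$ are any lifts to $I^\perp$. For Lagrangian $I$ we write $\la I|=\red_I$ and $|I\ra=\ind_I1$. The following hold up to $U_{4k}$.
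\begin{itemize}
\item[(R1)] If $\chi|_I=1$, then $\red_I$ and $\ind_I$ intertwine $X^v$, $\sx^v$ and $R_v$ for $v\in I^\perp$. For $X^v$ this is exact, and $\red_IX^c=\red_I$ for $c\in I$.
\item[(R2)] Both operations are transitive in $I$ and compatible with tensor products.
\item[(R3)] If $\omega(b,c)=\pm1$, then $\red_c\ind_b$ is the identity, under the identification $b^\perp/b\cong\{b,c\}^\perp\cong c^\perp/c$.
\end{itemize}
The first two follow from the definitions and the uniqueness of $i_I$. For the third, take a symplectic basis with $e_N=\pm c$ and $e_N''=b$. Then $i_cg=g\otimes\delta_0$ and $k^{1/2}i_bg=g\otimes\mathbf 1$, where $\mathbf1$ is the constant function.

By (R2) and (R3), a primitive Lagrangian $\Lambda$ with $\omega(\Lambda,c)=\Z$ satisfies
\begin{equation}\label{eq.lin}
\red_c|\Lambda\ra\doteq|\overline{\Lambda\cap c^\perp}\ra .
\end{equation}

\subsection{Horizontal families}\label{sub.hor}

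Let $\chi$, $t$ and a state $\Psi=w|t\ra$ depend holomorphically on parameters, with $w$ of bounded degree at each order in $h$. For a coordinate derivative $\partial$, define $u_\partial\in H\otimes\C$ by $\omega(u_\partial,v)=k\,\partial\log\chi(v)$. Call the family \emph{horizontal} if
\begin{equation}\label{eq.hor}
\partial\la l|w'\Psi\ra=h^{-1}\la l|w'\hat u_\partial\Psi\ra
\end{equation}
for all $\partial$, all $w'\in W$, and all constant $l$ transverse to $T$. Both sides take values in $\cV(\!(h)\!)$.

\begin{lemma}\label{lem.hor}
\textup{(a)} It suffices to check \eqref{eq.hor} locally for one $l$.

\textup{(b)} Horizontality is preserved by tensor products, by $\sx^n$, by $R_p$, and by $\red_I$ if $\chi|_I=1$ throughout the family.

\textup{(c)} If $\Psi$ and $\kappa\Psi$ are horizontal, with $\kappa$ a scalar series and $\Psi\not\equiv0\bmod h$, then $\kappa$ is locally constant.
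\end{lemma}

\begin{proof}
(a) Since $t$ stays isotropic, there is a symmetrized quadratic element $\beta\in W$ with $[\beta,\hat t_j]=\partial\hat t_j$. We claim that for constant $w$,
\[\partial\la l|w|t\ra=\la l|w\beta|t\ra .\]
Work at one parameter value, and change the basis $l$ so that $[\hat t_i,\hat l_j]=\delta_{ij}$ there. Both sides vanish for $w\in\hat l_jW$. For $w=w_1\hat t_j$, both equal $-\la l|w_1\,\partial\hat t_j|t\ra$; on the left this comes from differentiating $\la l|w_1\hat t_j|t\ra=0$.

It remains to treat $w=1$. Let $\frac12\sum\beta_{ij}(\hat l_i\hat t_j+\hat t_j\hat l_i)$ be the mixed part of $\beta$. Then $\partial t_i\equiv-\sum_j\beta_{ij}t_j$ modulo the span of $l$, so both sides equal $\frac12\sum\beta_{ii}\la l|t\ra$. This proves the claim.

The Fock module is simple, so the functionals $\la l|w'$ separate its points. Hence \eqref{eq.hor} for one $l$ is equivalent to $(\partial w+w\beta)|t\ra=h^{-1}\hat u_\partial\Psi$, which does not involve $l$.

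(b) The first two cases are clear from (a). For $R_p$ we have
\[R_p\,h^{-1}\hat u_\partial=\big(h^{-1}\hat u_\partial-\tfrac12\partial\log\chi(p)\big)R_p,\]
and the last term cancels the derivative of $\chi(p)^{1/2}$. For $\red_I$ we have $u_\partial\in I^\perp\otimes\C$, and we apply \eqref{eq.hor} with a basis $l$ that contains a basis of $I$.

(c) By \eqref{eq.hor}, $\partial\kappa\cdot\la l|w'\Psi\ra=0$ for all $w'$.
\end{proof}

Limits of states will mean limits of $t$ and of the coefficients of $w$. Reduction commutes with limits as long as the limiting $T$ meets $I\otimes\C$ trivially.

\section{Some identities of the tetrahedron state}

\subsection{The state of one tetrahedron}

Consider one tetrahedron with shape $z\ne0,1$, integers $f+f'+f''=1$, and a character $\chi$ whose $k$-th power is given by \eqref{eq.y}. Put
\begin{gather*}
\theta=\xi^f\chi(e),\qquad\theta''=\xi^{f''}\chi(e''),\qquad t=z''e''-z^{-1}e,\\
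Z=s^fX^e,\qquad Z'=s^{f'}X^{e'},\qquad Z''=s^{f''}X^{e''}.
\end{gather*}
Then $\theta^k=z$ and $\theta''^k=z''$. The line $T=\C t$ is spanned by $u_\partial$ as $z$ varies, so it does not depend on the quad. Also $Z'^{-1}=-ZZ''$, and therefore
\begin{equation}\label{eq.rot}
Z+Z'^{-1}-1=-Z\,(Z''+Z^{-1}-1).
\end{equation}

Let $G(m)=D_k^*(\theta^{-1})^{1/k}\,\theta''^m/(\zeta\theta^{-1};\zeta)_m$. Up to $U_k$, this function on $\Z/k$ is characterized by
\begin{equation}\label{eq.G}
\frac{G(m)}{G(m-1)}=\frac{\theta''}{1-\zeta^m\theta^{-1}},\qquad G(m)^k=\prod_{a=0}^{k-1}(1-\zeta^{m-a}\theta^{-1})^a .
\end{equation}
The \emph{tetrahedron state} at $\chi$ is
\[\Psi=R_p\Psi^0,\qquad\Psi^0(m)=G(m)\,\psi_\hbar(k\hat e,\theta,m)\,|t\ra,\qquad p=fe''-f''e .\]
Here $\Psi^0$ is a state at the character with values $\theta,\theta''$ on $e,e''$.

\begin{lemma}\label{lem.tet}
\textup{(a)} $(Z''+Z^{-1}-1)\Psi=0$. For any number of tetrahedra, every joint solution of these equations is a $\C[\![h]\!]$-multiple of the tensor product of their states.

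\textup{(b)} $\Psi$ is horizontal as $z$ varies.

\textup{(c)} Up to $\Gamma_0$, replacing $\chi$ by $\chi\zeta^{\omega(n,\cdot)}$ replaces $\Psi$ by $\sx^n\Psi$, and replacing $(\ff,\chi)$ by $(\ff+\omega(v,\cdot),\chi\xi^{-\omega(v,\cdot)})$ replaces $\Psi$ by $R_v\Psi$.

\textup{(d)} If $f''=0$, $z\to\infty$ and $\chi(e'')\to1$, then $\Psi$ tends to $|\Z e''\ra$ up to $\Gamma_0$.
\end{lemma}

\begin{proof}
By \eqref{eq.R} and Lemma~\ref{lem.hor}(b), we may assume $p=0$ in (a) and (b). Realize the Fock module by $\hat e=x/k$, $\hat e''=\partial_x$ and $|t\ra=z''^{-1/2}e^{-z'x^2/2k}$. Then $\la e|$ is evaluation at $x=0$.

For $\operatorname{Re}Y>0$, the termwise expansion of
\[\log(q\zeta^me^{-Y/k};q)_\infty=-\sum_{j\ge1}\frac{q^j\zeta^{mj}e^{-jY/k}}{j(1-q^j)}\]
in powers of $\hbar$ is
\[\mathcal E(Y,m)=\sum_{n\ge0}\frac{\hbar^{n-1}}{n!}\sum_{a=1}^kB_n\Big(\frac ak\Big)\Li_{2-n}(\zeta^{m+a}e^{-Y/k}).\]
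It therefore satisfies $\mathcal E(Y+\hbar,m-1)=\mathcal E(Y,m)+\log(1-\zeta^me^{-Y/k})$. Take $\theta=e^{Y/k}$ and principal branches for $\theta''$ and $\log z''$. Taylor expansion gives
\[\Psi(x,m)=\exp\Big(\mathcal E(Y+hx,m)-\frac{\Li_2(z^{-1})}{k\hbar}-\frac{x\log z''}{kh}\Big).\]
The difference equation for $\mathcal E$ now reads $Z''\Psi=(1-Z^{-1})\Psi$. Differentiation gives $\partial_Y\Psi=h^{-1}(\partial_x+z'x/k)\Psi$. This is \eqref{eq.hor} for $l=e$, because $u_{\partial_Y}=e''+z'e$. Both identities extend by analytic continuation over the connected curve $\theta''^k+\theta^{-k}=1$.

Any other solution has the form $g(x,m)\Psi$, with $g$ polynomial in $x$ at each order in $h$. The equation says $g(x+h,m-1)=g(x,m)$. Iterating $k$ times gives $(e^{kh\partial_x}-1)g=0$. So $g$ is independent of $x$, and then of $m$. With several tetrahedra the same argument applies in each variable.

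For (c), replacing $\theta''$ by $\zeta\theta''$ multiplies $\Psi^0(m)$ by $\zeta^m$. By \eqref{eq.G}, replacing $\theta$ by $\zeta\theta$ turns $\Psi^0(m)$ into $\Psi^0(m-1)$, up to $U_k$. These are the operators $\sx^{-e}$ and $\sx^{e''}$. The rest follows from \eqref{eq.R}.

In (d) we have $t\to e''$ and $\psi_\hbar\to1$, and $G$ tends to a constant in $U_k$. Finally $R_p\to\pm e^{hf\hat e''/2}$, which fixes $|e''\ra$ up to sign.
\end{proof}

\subsection{Change of quad}

\begin{proposition}\label{prop.quad}
Up to a factor in $\Gamma$, the state $\Psi$ does not depend on the quad.
\end{proposition}

\begin{proof}
Let $\Psi'$ be the state defined after the relabelling $(e,e',e'')\to(e',e'',e)$, for the same tetrahedron, flattening and character. By \eqref{eq.rot} and Lemma~\ref{lem.tet}(a), $\Psi'=\kappa\Psi$ with $\kappa\in\C[\![h]\!]^\times$. By Lemmas~\ref{lem.tet}(b) and~\ref{lem.hor}(c), $\kappa$ is locally constant in $z$. By Lemma~\ref{lem.tet}(c), its class modulo $\Gamma_0$ does not depend on the flattening or on $\chi$. As $\C\setminus\{0,1\}$ is connected, this class is a universal constant.

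The relabelling is an automorphism of $\omega$, so the same class compares each of the three quads with the next. Hence $\kappa^3\in\Gamma_0$, and $\kappa\in\Gamma$.
\end{proof}

\subsection{The pentagon identity}

Label the three tetrahedra of a 2--3 move by $1,2,3$ and the two others by $4,5$. Choose quads so that the central edge has the vector $c=e_1+e_2'+e_3'-2r$, and so that the angles correspond under the homomorphism $\iota$ with $\iota(r)=r$ and
\begin{equation}\label{eq.iota}
e_4\mapsto e_2+e_3'',\qquad e_4''\mapsto e_1''+e_2'',\qquad e_5\mapsto e_2''+e_3,\qquad e_5''\mapsto e_1''+e_3''.
\end{equation}
This is the usual correspondence \cite{DG1}, with one tetrahedron relabelled. It identifies $H_4\oplus H_5$ with $c^\perp/c$ as symplectic lattices.

The shapes satisfy $z_1=(z_2-1)(z_3-1)$, $z_4=z_2z_3''$ and $z_5=z_2''z_3$. They range over the connected set given by $z_2,z_3\ne0,1$ and $z_2z_3\ne z_2+z_3$. Let $T$ be the sum of the three lines $\C t_j$. Since $\omega(t_1,c)=z_1''\ne0$, we have $c\notin T$. The space $T\cap c^\perp$ is spanned by the vectors $u_\partial$ of this two-parameter family, so it maps onto $\C t_4\oplus\C t_5$.

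\begin{proposition}\label{prop.23}
Suppose $\ff(c)=0$ and $\chi(c)=1$. Give the tetrahedra $4,5$ the flattening and character pulled back by $\iota$. Then
\[\red_c(\Psi_1\otimes\Psi_2\otimes\Psi_3)\doteq\Psi_4\otimes\Psi_5 .\]
\end{proposition}

\begin{proof}
The flattening with $f_j=f_j''=0$ for $j=1,2,3$ satisfies $\ff(c)=0$ and pulls back to the flattening of the same form. Any other allowed flattening differs from it by $\omega(p,\cdot)$ with $p\in c^\perp$. By (R1) and Lemma~\ref{lem.tet}(c), it suffices to treat this one. Then
\[Z_4=Z_2Z_3'',\quad Z_4''=Z_1''Z_2'',\quad Z_5=Z_2''Z_3,\quad Z_5''=Z_1''Z_3'',\quad X^c=Z_1Z_4^{-1}Z_5^{-1}.\]
Put $\Psi=\Psi_1\otimes\Psi_2\otimes\Psi_3$, and write $\equiv$ for equality after applying $\red_c$. The equations of the tetrahedra $1$, $3$ and $2$ give in turn
\begin{align*}
Z_4''\Psi&=(Z_2''-Z_1^{-1}Z_2'')\Psi\equiv(Z_2''-Z_4^{-1}Z_3^{-1})\Psi\\
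&=(Z_2''+Z_2^{-1}-Z_4^{-1})\Psi=(1-Z_4^{-1})\Psi .
\end{align*}
Exchanging $2$ and $3$ gives the equation of tetrahedron $5$. So $\red_c\Psi=\kappa\,\Psi_4\otimes\Psi_5$ by Lemma~\ref{lem.tet}(a).

Both sides are horizontal, so $\kappa$ is locally constant. Its class modulo $\Gamma_0$ is independent of $\chi$ by (R1) and Lemma~\ref{lem.tet}(c). It is thus constant on the set of shapes.

Now let $z_2,z_3\to\infty$, so that all five shapes tend to $\infty$. The vectors $c,e_1'',e_2'',e_3''$ are part of a basis, so we can arrange $\chi(c)=1$ and $\chi(e_j'')\to1$. By Lemma~\ref{lem.tet}(d), $\Psi$ tends to $|\Lambda\ra$, where $\Lambda$ is spanned by $e_1'',e_2'',e_3''$. Likewise $\Psi_4\otimes\Psi_5$ tends to $|\Z e_4''\oplus\Z e_5''\ra$. We have $\omega(e_1'',c)=1$, and $\Lambda\cap c^\perp$ is spanned by $\iota e_4''$ and $\iota e_5''$. So \eqref{eq.lin} gives $\kappa\in\Gamma_0$.
\end{proof}

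\subsection{The pillow identity}

A 0--2 move inserts two tetrahedra $1,2$ that meet along an edge of degree two. Choose quads so that this edge has the vector $c=e_1+e_2-2r$, and put $b=e_1''+e_2'$. The shapes satisfy $z_1z_2=1$, hence $z_1''z_2'=1$. As above $c\notin T$, and $T\cap c^\perp$ maps onto the line $\C b$.

\begin{proposition}\label{prop.02}
Suppose $f_1+f_2=2$, $f_1''=f_2'=0$ and $\chi(b)=\chi(c)=1$. Then
\[\red_c(\Psi_1\otimes\Psi_2)\approx|\Z b\ra .\]
\end{proposition}

\begin{proof}
We have $Z_1Z_2=qX^c$, $X^b=Z_1''Z_2'$ and $Z_2Z_2'=qZ_2'Z_2$. With $\Psi=\Psi_1\otimes\Psi_2$,
\[X^b\Psi=(1-Z_1^{-1})Z_2'\Psi\equiv(1-q^{-1}Z_2)Z_2'\Psi=Z_2'(1-Z_2)\Psi=\Psi,\]
where the last step uses \eqref{eq.rot}. The uniqueness argument of Lemma~\ref{lem.tet}(a) shows that every state fixed by $X^b$ is a multiple of $|\Z b\ra$. So $\red_c\Psi=\kappa|\Z b\ra$.

The constant family $|\Z b\ra$ is horizontal, because $\bar u_\partial\in\C b$. As before, $\kappa$ is constant modulo $\Gamma_0$.

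Let $z_1\to\infty$, with $\chi(e_1'')\to1$. Then $z_2''\to\infty$ and $\chi(e_2')\to1$. Apply Lemma~\ref{lem.tet}(d) to the first tetrahedron and, after Proposition~\ref{prop.quad}, to the second with the quad $e_2''$. Up to $\Gamma$, the limit of $\Psi$ is $|\Z e_1''\oplus\Z e_2'\ra$. Now \eqref{eq.lin} gives $\kappa\in\Gamma$.
\end{proof}

\section{Proofs}

\subsection{Some properties of the gluing lattice}

We return to the notation of Section~\ref{sub.NZ}. Put $T=\bigoplus\C t_j$. If $l_i$ are the rows of a datum, then $\omega(t_j,l_i)$ is the $(i,j)$ entry of $\bA\Delta_{z''}+\bB\Delta_z^{-1}$. So $D\ne0$ if and only if $T$ is transverse to $L$.

\begin{lemma}\label{lem.moves}
Let $\cT'$ be obtained from $\cT$ by one move, both triangulations being essential.

\textup{(a)} For a 2--3 move, $\tilde L_0'=\iota\tilde L_0+\Z c$, where $\iota$ is the identity on the other tetrahedra.

\textup{(b)} For a 0--2 move, there are $\alpha\in\tilde H$ and $d\equiv\alpha+e_1-2r$ modulo $b$ and $c$ such that
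\[\tilde L_0'=\jmath\tilde L_0+\Z c+\Z d,\qquad\text{where }\jmath(v)=v+\omega(\alpha,v)\,b .\]
Moreover $\omega(b,d)=1$, and $c^\perp/c$ is the orthogonal sum of $\jmath H$ and $\Z b\oplus\Z d$.
\end{lemma}

\begin{proof}
(a) Besides \eqref{eq.iota}, we have modulo $c$
\begin{gather*}
\iota e_4'\equiv e_1'+e_3,\qquad\iota e_5'\equiv e_1'+e_2,\\
\iota(e_4+e_5)\equiv e_1,\qquad\iota(e_4'+e_5'')\equiv e_2',\qquad\iota(e_4''+e_5')\equiv e_3'.
\end{gather*}
So $\iota$ matches the nine dihedral angles of the bipyramid in its two subdivisions. This settles the edge vectors.

On the cusp tori, the move subdivides two triangles and flips the diagonals of three quadrilaterals. In a subdivided triangle, let each arc pass around the same corner as before. In a quadrilateral, a normal arc with $n$ vertices on its left contributes the sum of the angles at these vertices minus $(n-1)r$, for either diagonal. This settles the peripheral vectors.

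(b) The move opens two triangles that share an edge. That edge splits into two halves, which receive the angles $e_1$ and $e_2$. Each of the four other edges of the triangles receives $b$ or $e_1'+e_2''=-b-c$.

Let $d$ be the vector of the half that receives $e_1$, and let $\alpha$ be the sum of the old angles around it. The vectors of the two halves add up to the old edge vector, modulo $b$ and $c$. A normal curve that crosses an opened triangle can be continued around one of the four other edges, and so changes by $\pm b$ modulo $c$.

Thus $\tilde L_0'$ is generated by $c$, $d$ and vectors $v+n_vb$, where $v$ runs over the generators of $\tilde L_0$. We have $\omega(b,d)=\omega(e_1'',e_1)=1$, so isotropy of $L_0'$ forces $n_v=\omega(\alpha,v)$. The same computation shows that $\jmath H$ is orthogonal to $b$ and $d$. Since $b$ and $e_1$ form a basis of the pillow's part of $c^\perp/c$, the last claim follows.
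\end{proof}

\begin{lemma}\label{lem.trans}
For every essential triangulation, $T$ is transverse to $L$ and $y|_L=1$.
\end{lemma}

\begin{proof}
The restriction $y|_L$ does not depend on the flattening, since two flattenings differ by a functional that vanishes on $L$. Consider the triangulation of (T3). The assignment $e_j\mapsto\log z_j-\pi if_j$, $e_j''\mapsto\log z_j''-\pi if_j''$ is a logarithm of $y$ that vanishes on $L_0$, hence on $L$. So both claims hold there.

By Lemma~\ref{lem.moves}, $L'/c$ is $L$ after a 2--3 move and $\jmath L\oplus\Z d$ after a 0--2 move. The image of $T'\cap c^\perp$ is $T$ and $\jmath T\oplus\C b$, respectively. For compatible flattenings (chosen as in Section~\ref{sub.inv}), $y'$ induces $y$ and is trivial on $c$, and in the second case on $b$ and $d$. So each claim holds for $\cT'$ if and only if it holds for $\cT$. Now apply (T2).
\end{proof}

The next congruence is the parity condition discussed in \cite[Sec.~6.2]{GZ}.

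\begin{lemma}\label{lem.parity}
If $a\cdot e+a''\cdot e''-\nu r\in\tilde L_0$, then $\nu\equiv a\cdot a''\pmod2$. In particular $\eta_j\equiv Q_{jj}\pmod 2$ for a $\Z$-nondegenerate datum.
\end{lemma}

\begin{proof}
The function $\wp=a\cdot a''+\nu\bmod2$ on $\tilde H$ satisfies $\wp(v+w)=\wp(v)+\wp(w)+\omega(v,w)$. It vanishes on every angle and on $2\tilde H$. It is additive on $\tilde L_0$, so it suffices to consider a generator.

Modulo $2\tilde H$, a generator is the sum of the angles passed by a closed path that enters and leaves each tetrahedron through different faces. So $\wp$ counts the pairs of passages through one tetrahedron that give different angles. Two passages give different angles exactly when they have one face in common, and equal angles when they have none or two.

Hence $\wp\equiv\sum\binom{n_\sigma}2$, where $\sigma$ runs over the faces of all tetrahedra and $n_\sigma$ is the number of times the path crosses $\sigma$. Each triangle of $\cT$ occurs twice in this sum, so the sum is even.
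\end{proof}

\begin{lemma}\label{lem.prim}
$L_0=L$ if and only if $H_1(M(\mu);\Z/2)=0$.
\end{lemma}

\begin{proof}
By (T1), $L_0=L$ if and only if the image of $L_0$ in $H/2H$ has dimension $N$. The space $\mathcal Z$ of mod $2$ cycles in the dual graph of $\cT$ has dimension $N+1$. A cycle marks an even number of faces of each tetrahedron. Send two marked faces to the angle between them, and send none or four to $0$.

This defines a linear map $\mathcal Z\to H/2H$. Its kernel consists of $0$ and the cycle that marks all faces, which is the sum of the loops around all edges. The generators of $L_0$ reduce to the images of the edge loops and of the curves $\mu$. So the dimension is $N$ exactly when these cycles span $\mathcal Z$. Since $\mathcal Z$ modulo the edge loops is $H_1(M;\Z/2)$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.inv}}\label{sub.inv}

Choose an essential triangulation, quads and a flattening. Since $L$ is primitive and $y|_L=1$, there is a character $\chi$ with $\chi^k=y$ and $\chi|_L=1$. By Lemma~\ref{lem.trans} we may define
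\begin{equation}\label{eq.Phi}
\Phi_{M,\mu,\xi}=\la L|\,\Psi_1\otimes\dots\otimes\Psi_N\ra .
\end{equation}
To write this out, let $l$ be a $\Z$-basis of $L$, let $\lambda=i_L^*$, and put
\[p=f\cdot e''-f''\cdot e,\qquad\Theta=\prod_j\theta_j''^{f_j}\theta_j^{-f_j''},\qquad G(m)=\prod_jG_j(m_j).\]
Then
\begin{equation}\label{eq.expl}
\Phi=\la l|t\ra\,\Theta^{1/2}\lambda(GJ),\qquad J(m)=\frac{\la l|e^{h\hat p/2}\prod_j\psi_\hbar(k\hat e_j,\theta_j,m_j)|t\ra}{\la l|t\ra}.
\end{equation}
Odd powers of $h$ in $J$ multiply elements of odd degree in $W$, which pair to zero. So $\Phi\in\C[\![\hbar]\!]$. The coefficients of $J(m)$ are rational functions over $F(\zeta)$ of the numbers $\zeta^{m_j}\theta_j^{-1}$.

\smallskip\noindent\emph{Auxiliary choices.}
By Lemma~\ref{lem.tet}(c), a change of $\chi$ applies $\sx^n$ to the state, and a change of flattening applies $R_v$. Here $n,v\in L^\perp=L$, so by (R1) the value of $\la L|$ changes only by $\Gamma_0$. A change of quads changes $\Phi$ by $\Gamma$, by Proposition~\ref{prop.quad}.

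\smallskip\noindent\emph{The 2--3 move.}
Choose $\ff$ and $\chi$ on $\cT'$ and pull them back by $\iota$. By Lemma~\ref{lem.moves}(a) they are admissible for $\cT$. By (R2), $\la L'|\doteq\la L|\red_c$. Proposition~\ref{prop.23} then gives $\Phi'\doteq\Phi$.

\smallskip\noindent\emph{The 0--2 move.}
Choose $\ff$ and $\chi$ on $\cT$. Extend $\ff$ by
\[f_1''=f_2'=0,\qquad f_1=2-\ff(\alpha),\qquad f_2=2-f_1 .\]
This vanishes on $b,c,d$, so it is a flattening of $\cT'$. Extend $\chi$ to a $k$-th root of $y'$ that is trivial on $b,c,d$; this is possible because $c^\perp=H\oplus\Z b\oplus\Z c\oplus\Z d$ is primitive. Let $\Psi$ be the product of the states of $\cT$. Then Proposition~\ref{prop.02}, (R2) and (R3) give
\[\Phi'\approx\la\jmath L\oplus\Z d|\ind_b\Psi\ra\doteq\la L|\red_d\ind_b\Psi\ra\doteq\Phi .\]
Together with (T2), this proves invariance.

\smallskip\noindent\emph{Comparison with \eqref{eq.DG}.}
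Suppose $\det\bB=\pm1$. Then $L=L_0$ has the basis $l_j=\sum_iQ_{ij}e_i+e_j''$, and $\la l|t\ra\doteq D^{-1/2}$. For any choice of $\theta$, the condition $\chi|_L=1$ holds with
\begin{equation}\label{eq.thpp}
\theta_j''=\xi^{\eta_j}\prod_i\theta_i^{-Q_{ij}}.
\end{equation}
The covector $g\mapsto k^{-N/2}\sum_m(-\xi)^{m\cdot Qm}g(m)$ is invariant under all $\sx^{l_j}$, has norm one, and is positive on $\delta_0$. By Lemma~\ref{lem.gauss} it equals $\lambda$ up to $U_{4k}$. By \eqref{eq.thpp},
\[(-\xi)^{m\cdot Qm}G(m)=a_m(\theta)\prod_jD_k^*(\theta_j^{-1})^{1/k}.\]

In the function model of the Fock module, $\hat l_j=\partial_{x_j}+(Qx)_j/k$. Formal integration against $e^{x\cdot Qx/2k}$ kills the image of each $\hat l_j$. So $\la l|P(x)|t\ra/\la l|t\ra$ is the Gaussian bracket of $P$ used to define $J_m$. Finally $p=f\cdot l-\eta\cdot e$, which gives
\[\la l|e^{h\hat p/2}=\la l|\exp\Big(-\frac h{2k}x\cdot\eta+\frac\hbar{8k}f\cdot\eta\Big).\]
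Thus $J(m)=J_m(\theta)$. Since $\Theta^k=z''^fz^{-f''}$, formula \eqref{eq.expl} is \eqref{eq.DG} up to $U_{4k}$. \qed

\subsection{Proof of Theorem~\ref{thm.exist}}

A datum is $\Z$-nondegenerate exactly when $L_0+\bigoplus\Z e_j=H$. This forces $L_0=L$, so the condition is necessary by Lemma~\ref{lem.prim}. Conversely, assume $L_0=L$ and start with any essential triangulation.

We first find primitive rank one sublattices $\Lambda_j\subset H_j$ with
\begin{equation}\label{eq.good}
\textstyle L+\bigoplus_j\Lambda_j=H .
\end{equation}
The projection of $L$ to $H_1$ is nonzero modulo every prime. Otherwise an isotropic space of dimension $N$ would lie in a symplectic space of dimension $2N-2$. By the theory of elementary divisors, the projection therefore contains a primitive vector. So there are $v\in H_1$ and $w\in L$ with $\omega(v,w)=1$.

Take $\Lambda_1=\Z v$. The image $\bar L$ of $L\cap v^\perp$ in $v^\perp/v=\bigoplus_{j>1}H_j$ is a primitive Lagrangian, and $H/(L+\Lambda_1)\cong(v^\perp/v)/\bar L$. Induction on $N$ gives \eqref{eq.good}.

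We now change the triangulation until every $\Lambda_j$ is spanned by an angle. Let $\alpha$ be an angle of a tetrahedron $\Delta$, and make the 0--2 move along the two faces of $\Delta$ that enclose $\alpha$. This is Matveev's V-move \cite{Ma}. The new edges are homotopic to edges of $\Delta$, so the new triangulation is essential. Call the new tetrahedra $1$ and $2$, as in Lemma~\ref{lem.moves}(b), with $1$ next to $\Delta$. In $H'/L'$ we then have
\[e_1=-\alpha,\qquad e_2=\alpha,\qquad v+\omega(\alpha,v)b=0\quad(v\in L),\]
and these are all the relations.

If we also set $e_1'=e_2'=0$, then $b=\alpha$. If instead we set $e_1''=e_2''=0$, then $b=-\alpha$. The resulting quotient of $H'/L'$ is $H/\tau_\alpha^{\pm1}L$, where $\tau_\alpha(v)=v+\omega(\alpha,v)\alpha$. The map $\tau_\alpha$ is the identity on the other summands of $H$. So \eqref{eq.good} holds in the new triangulation if we replace $\Lambda_\Delta$ by $\tau_\alpha^{\pm1}\Lambda_\Delta$, with the sign of our choice, and give the two new tetrahedra the lines spanned by the angles just set to zero.

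The maps $\tau_\alpha$ generate $SL(H_\Delta)\cong SL_2(\Z)$, which is transitive on primitive vectors. Hence finitely many such moves turn $\Lambda_\Delta$ into the span of an angle. Do this for each original tetrahedron, and take the resulting angles as the quads. \qed

\subsection{Proof of Theorem~\ref{thm.arith}}

We may assume $\Phi\ne0$. The covector $\lambda$ is proportional to the inner product with the projection of some $\delta_m$ to the line fixed by $L$. That projection is defined over $\Q(\xi)$. Its squared norm is $k^{-N}$ times the order of a subgroup of $L/kL$. Hence
\begin{equation}\label{eq.lam}
\lambda=\rho\,\lambda_0,\qquad\lambda_0\text{ defined over }\Q(\xi),\quad\rho\text{ a unit at all primes not dividing }k .
\end{equation}

\smallskip\noindent\emph{Part} (a).
An automorphism $\sigma$ of $\overline\Q$ over $F(\xi)$ takes $\chi$ to another admissible character $\chi\zeta^{\omega(n,\cdot)}$, with $n\in L$. By \eqref{eq.G} and the form of $J$, it takes $GJ$ to a constant multiple of $\sx^n(GJ)$. So it multiplies $\lambda_0(GJ)$ by a constant, and it fixes the ratios of the coefficients.

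\smallskip\noindent\emph{The factorization in} (b).
We refine the Galois argument of \cite[Sec.~3]{DG2}. By Theorems~\ref{thm.exist} and~\ref{thm.inv} we may use a $\Z$-nondegenerate datum. By \eqref{eq.expl} and \eqref{eq.thpp},
\[\delta^{1/2}\Phi\doteq k^{-N/2}\,\theta^{(k-1)\eta/2}\,P\,S(\hbar),\qquad P=\prod_jD_k^*(\theta_j^{-1})^{1/k},\quad S=\sum_ma_mJ_m .\]
By Lemma~\ref{lem.parity}, $m\cdot Qm+m\cdot\eta$ is even. So $(-\xi)^{m\cdot Qm}\xi^{m\cdot\eta}$ is $(-1)^{m\cdot\eta}$ times an integer power of $\zeta$.

Let $\sigma$ be an automorphism over $F(\zeta)$, say $\sigma\theta_j=\zeta^{-n_j}\theta_j$. The definitions give $\sigma a_m=a_{m+n}/a_n$ and $\sigma J_m=J_{m+n}$. Hence $\sigma S=S/a_n$. If $S_0$ is the first nonzero coefficient of $S$, it follows that $g=S/S_0$ has coefficients in $F(\zeta)$.

By \eqref{eq.G} and the gluing equations $z_j''=(-1)^{\eta_j}\prod_iz_i^{-Q_{ij}}$,
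\[\frac{\sigma(P^k)}{P^k}=\prod_j\frac{z_j''^{n_j}}{(\zeta\theta_j^{-1};\zeta)_{n_j}^k}=(-1)^{(k+1)\,n\cdot\eta}\,a_n^k .\]
Also $\sigma$ multiplies $\theta^{k(k-1)\eta/2}$ by $(-1)^{(k-1)\,n\cdot\eta}$. Therefore $(\theta^{(k-1)\eta/2}PS_0)^k\in F(\zeta)$. Finally $k^{Nk/2}\in U_4\cdot\Q(\zeta)$: this is clear for even $k$, and follows from the quadratic Gauss sum for odd $k$. So $\delta^{1/2}\Phi\doteq\varepsilon^{1/k}g$ with $\varepsilon\in F(\zeta)^\times$.

\smallskip\noindent\emph{The order of $\varepsilon$.}
Fix $\mathfrak p\nmid k$. Let $E$ be the maximal unramified extension of the completion of $F(\zeta)$ at $\mathfrak p$, with uniformizer $\varpi$. It contains $\xi$ and the $k$-th roots of all its units. Extend $\ord=\ord_{\mathfrak p}$ to $\overline E\supset\overline\Q$. We must show that the first nonzero coefficient of $\delta^{1/2}\Phi$ has integral order.

By Theorem~\ref{thm.inv}, applied at levels $k$ and $1$, this order does not depend on the quads. Choose them so that each $z_j''$ is a unit and $n_j=\ord z_j\le0$. This is possible because either $z_j,z_j',z_j''$ are all units or one of them has negative order.

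Put $n=\sum n_je_j''$. Then $\omega(n,\cdot)=\ord y(\cdot)$ vanishes on $L$, so $n\in L=L_0$. Put $\nu_0=\sum n_jf_j''$. Then $n-\nu_0r\in\tilde L_0$, so $\nu_0$ is even by Lemma~\ref{lem.parity}. By \eqref{eq.expl},
\begin{equation}\label{eq.ord}
\delta^{1/2}\Phi\doteq\Theta^{(1-k)/2}\lambda(GJ),\qquad\ord\Theta^{(1-k)/2}=\frac{\nu_0}2-\frac{\nu_0}{2k}.
\end{equation}

We have $\theta_j''\in E$, while $\theta_j$ and the units $G_j(m)$ lie in $E(\varpi^{1/k})$. Let $\sigma$ be the automorphism of this field over $E$ with $\sigma\varpi^{1/k}=\zeta\varpi^{1/k}$. For nonzero $x$ we have $\sigma x/x\equiv\zeta^{k\ord x}$ modulo the maximal ideal. In particular $\sigma\theta_j=\zeta^{n_j}\theta_j$, so $\sigma J=\sx^nJ$.

By \eqref{eq.G}, $\sigma G_j(m)=\rho_jG_j(m-n_j)$ for some $\rho_j\in U_k$. Modulo the maximal ideal, $\sigma G_j(m)\equiv G_j(m)$, and $G_j(m)\equiv\theta_j''G_j(m-1)$ whenever $n_j<0$. So $\rho_j\equiv\theta_j''^{n_j}$, and
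\[\prod_j\rho_j\equiv\prod_j\theta_j''^{n_j}=\chi(n)\,\xi^{\nu_0}=\zeta^{\nu_0/2}.\]
Both ends lie in $U_k$ and $\mathfrak p\nmid k$, so they are equal. As $\lambda_0\sx^n=\lambda_0$, we obtain
\[\sigma\big(\lambda_0(GJ)\big)=\zeta^{\nu_0/2}\,\lambda_0(GJ).\]
By \eqref{eq.lam}, every nonzero coefficient of $\lambda(GJ)$ therefore has order in $\nu_0/2k+\Z$. With \eqref{eq.ord}, this gives $\frac1k\ord\varepsilon\in\nu_0/2+\Z=\Z$. \qed

\begin{thebibliography}{GSWZ}
\bibitem[BB]{BB} S. Baseilhac and R. Benedetti, \emph{Quantum hyperbolic invariants of 3-manifolds with $PSL(2,\C)$-characters}, Topology 43 (2004).
\bibitem[BR]{BR} V. Bazhanov and N. Reshetikhin, \emph{Remarks on the quantum dilogarithm}, J. Phys. A 28 (1995).
\bibitem[CGZ]{CGZ} F. Calegari, S. Garoufalidis and D. Zagier, \emph{Bloch groups, algebraic $K$-theory, units, and Nahm's conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023), 383--426.
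\bibitem[Di1]{Di1} T. Dimofte, \emph{Quantum Riemann surfaces in Chern--Simons theory}, Adv. Theor. Math. Phys. 17 (2013).
\bibitem[Di2]{Di2} T. Dimofte, \emph{Complex Chern--Simons theory at level $k$ via the 3d--3d correspondence}, Comm. Math. Phys. 339 (2015).
\bibitem[DG1]{DG1} T. Dimofte and S. Garoufalidis, \emph{The quantum content of the gluing equations}, Geom. Topol. 17 (2013).
\bibitem[DG2]{DG2} T. Dimofte and S. Garoufalidis, \emph{Quantum modularity and complex Chern--Simons theory}, arXiv:1511.05628.
\bibitem[FK]{FK} L. Faddeev and R. Kashaev, \emph{Quantum dilogarithm}, Mod. Phys. Lett. A 9 (1994), 427--434.
\bibitem[Fe]{Fe} B. Fedosov, \emph{A simple geometrical construction of deformation quantization}, J. Differential Geom. 40 (1994).
\bibitem[GSWZ]{GSWZ} S. Garoufalidis, P. Scholze, C. Wheeler and D. Zagier, \emph{The Habiro ring of a number field}, arXiv:2412.04241.
\bibitem[GSW]{GSW} S. Garoufalidis, M. Storzer and C. Wheeler, \emph{Perturbative invariants of cusped hyperbolic 3-manifolds}, arXiv:2305.14884.
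\bibitem[GY]{GY} S. Garoufalidis and T. Yu, \emph{On the Bonahon--Wong--Yang invariants of pseudo-Anosov maps}, arXiv:2501.00250.
\bibitem[GZ]{GZ} S. Garoufalidis and D. Zagier, \emph{Knots, perturbative series and quantum modularity}, arXiv:2111.06645.
\bibitem[KSS]{KSS} T. Kalelkar, S. Schleimer and H. Segerman, \emph{Connecting essential triangulations I: via 2-3 and 0-2 moves}, arXiv:2405.03539.
\bibitem[Ma]{Ma} S. Matveev, \emph{Algorithmic topology and classification of 3-manifolds}, 2nd ed., Springer, 2007.
\bibitem[MW]{MW} S. Ming and B. Wu, \emph{Adjoint Reidemeister torsion from hyperbolic gluing equations}, arXiv:2609.29299.
\bibitem[Ne]{Ne} W. Neumann, \emph{Combinatorics of triangulations and the Chern--Simons invariant for hyperbolic 3-manifolds}, in Topology '90, de Gruyter, 1992, 243--271.
\bibitem[NR]{NR} W. Neumann and A. Reid, \emph{Arithmetic of hyperbolic manifolds}, in Topology '90, de Gruyter, 1992.
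\bibitem[NZ]{NZ} W. Neumann and D. Zagier, \emph{Volumes of hyperbolic three-manifolds}, Topology 24 (1985), 307--332.
\bibitem[PW]{PW} T. Pandey and K. H. Wong, \emph{Geometry of fundamental shadow link complements and applications to the 1-loop conjecture}, arXiv:2308.06643.
\bibitem[Za]{Za} D. Zagier, \emph{Quantum modular forms}, in Quanta of Maths, Clay Math. Proc. 11, 2010.
\end{thebibliography}

\end{document}
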